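# The steady hydrodynamic limit of the Boltzmann equation for large data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the steady hard-sphere Boltzmann equation in a smooth bounded domain of $\mathbb R^3$ with diffuse reflection, in the incompressible scaling. The rescaled force, gravity, wall velocity and wall temperature may be arbitrarily large. For small Knudsen number $\varepsilon$, positive solutions exist. All solutions obeying fixed pointwise bounds, which require no closeness to equilibrium, approach Leray's steady Navier–Stokes–Fourier solutions strongly. For generic forces the kinetic and fluid solutions are in bijection, and the $L^2$ error has the optimal order $\varepsilon$. The eigenvalues governing the stability of corresponding solutions also converge.

## 1. Introduction

### 1.1 The problem

Let $\Omega\subset\mathbb R^3$ be bounded and connected, with smooth boundary and outer normal $n$. Let $\gamma=\partial\Omega\times\mathbb R^3$ and $\gamma_\pm=\{\pm n\cdot v>0\}$. Fix the following data, **of any size**:

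- a smooth potential $\varphi$ with mean zero, and a force $\Phi\in C^1(\overline\Omega)$;
- a smooth function $\theta_w$ and a smooth tangent field $u_w$ on $\partial\Omega$.

Put $E=-\nabla\varphi+\varepsilon\Phi$ and $D=v\cdot\nabla_x+\varepsilon E\cdot\nabla_v$. We study
$$DF=\varepsilon^{-1}Q(F,F),\qquad F|_{\gamma_-}=jM_w,\qquad \iint F\,dx\,dv=|\Omega|. \tag{1}$$
Here $Q(F,F)=\iint b\,(F'F_*'-FF_*)\,d\omega\,dv_*$ with $b=|(v-v_*)\cdot\omega|$, and
$$j=\int_{n\cdot v>0}F\,(n\cdot v)\,dv,\qquad M_w=\frac1{2\pi(1+\varepsilon\theta_w)^2}\exp\Big(-\frac{|v-\varepsilon u_w|^2}{2(1+\varepsilon\theta_w)}\Big).$$

Write $F=\mu+\varepsilon\sqrt\mu f$, where $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$. For $V=(u,\theta)$, let $\bar\theta$ be the mean of $\theta$ and set
$$f_V=\Big(u\cdot v+\theta\,\frac{|v|^2-5}2+\bar\theta\Big)\sqrt\mu,\qquad f^0_V=f_V-\varphi\sqrt\mu .$$
Formally $f\to f_V^0$, where
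$$\begin{gathered}u\cdot\nabla u+\nabla\mathfrak p=\mathfrak v\Delta u+\theta\nabla\varphi+\Phi,\qquad \operatorname{div}u=0,\\ u\cdot\nabla(\theta+\tfrac25\varphi)=\kappa\Delta\theta,\qquad (u,\theta)|_{\partial\Omega}=(u_w,\theta_w).\end{gathered}\tag{2}$$
The constants $\mathfrak v,\kappa>0$ are defined in §2.3.

Let $\mathfrak F$ be the set of $H^1$ solutions of (2). Leray's argument [19] shows that it is nonempty for all data. Elliptic regularity gives $V\in C^2(\overline\Omega)$ and $\mathfrak p\in C^1(\overline\Omega)$. We call $V$ *nondegenerate* if the linearization of (2) at $V$, with zero boundary values, has trivial kernel.

### 1.2 Previous work

For the time-dependent equation, the large-data limit was proved by Golse and Saint-Raymond [16], completing the program of [4]. That theory starts from a bound on the initial entropy, which has no steady counterpart. Aoki, Golse and Kosuge [1] derived (2) formally and raised the question of an existence theory for the forced steady Boltzmann equation parallel to that for Navier–Stokes.

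The main result in general domains is due to Esposito, Guo, Kim and Marra [11]. They take $\varphi=0$, $u_w=0$, and **small** $\Phi,\theta_w$. They construct a solution, unique among those with small $f$, with $L^2$ error $O(\varepsilon^{1/2})$. They deduce its positivity from its dynamical stability.

Later work also assumes small data. It covers uniform convergence in convex domains [23], inflow conditions [21], Maxwell boundary conditions [20], and the different ghost-effect regime [12]. In special geometries there are results for slabs [13], and for Taylor–Couette and Bénard flows near their first bifurcation [3, 2]. To my knowledge, even the existence of solutions of (1) for general large data was open.

### 1.3 Results

Let $L$ be the linearized collision operator and $\Gamma$ the symmetric bilinear term, so that $Q(F,F)=\sqrt\mu\,(-\varepsilon Lf+\varepsilon^2\Gamma(f,f))$. Let $P$ be the orthogonal projection onto $\ker L$, and $f^\perp=f-Pf$. Set
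$$w_0=e^{|v|^2/8},\qquad w=\langle v\rangle w_0 .$$
For $p<\infty$, $\|\cdot\|_p$ is the norm of $L^p(\Omega;L^2(\nu\,dv))$, where $\nu\asymp\langle v\rangle$ is the collision frequency. The essential supremum is $\|\cdot\|_\infty$.

Fix **any** $N\ge100$. Let $\mathfrak B_\varepsilon$ be the set of distributional solutions of (1) such that
$$0\le F\le N\langle v\rangle^{-1}e^{-3|v|^2/8},\qquad F\ge N^{-1}\ \text{ for }|v|\le1. \tag{3}$$
Constants, and the meaning of "small $\varepsilon$", may depend on $\Omega$, the data and $N$.

**Theorem A (existence and convergence).** *For small $\varepsilon$, the set $\mathfrak B_\varepsilon$ is nonempty. Every $F\in\mathfrak B_\varepsilon$ is strictly positive and satisfies*
$$\|f\|_6+\varepsilon^{-1}\|f^\perp\|_2+\varepsilon^{1/2}\|wf\|_\infty\le C .$$
*Moreover,*
$$\lim_{\varepsilon\to0}\ \sup_{F\in\mathfrak B_\varepsilon}\ \inf_{V\in\mathfrak F}\|f-f^0_V\|_4=0 .$$
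*Conversely, every isolated $V\in\mathfrak F$ of nonzero Leray–Schauder index is a limit of elements of $\mathfrak B_\varepsilon$.*

**Theorem B (exact correspondence).**

*(i) Let $V\in\mathfrak F$ be nondegenerate. There is $r_0>0$ such that, for small $\varepsilon$, exactly one $F^\varepsilon\in\mathfrak B_\varepsilon$ has $\|f^\varepsilon-f_V^0\|_4<r_0$. It satisfies $\|wf^\varepsilon\|_\infty\le C$ and*
$$\|f^\varepsilon-f^0_V\|_2\le C\varepsilon,\qquad \big\|\varepsilon^{-1}(f^{\varepsilon})^\perp-L^{-1}\big(\Gamma(f_V^0,f_V^0)-v\cdot\nabla f_V\big)\big\|_2\le C\varepsilon^{1/2}.$$

*(ii) Fix $\varphi,u_w,\theta_w$. For $\Phi$ in an open dense subset of $C^1(\overline\Omega)$, all elements of $\mathfrak F$ are nondegenerate. Whenever they are, $\mathfrak F$ has a finite odd number of elements, and (i) defines a bijection $\mathfrak F\to\mathfrak B_\varepsilon$ for small $\varepsilon$.*

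The last estimate in (i) gives the laws of Newton and Fourier in a strong norm. It also shows that the rate $\varepsilon$ is optimal unless the displayed corrector vanishes.

For the next theorem, linearize $\varepsilon\partial_tF+DF=\varepsilon^{-1}Q(F,F)$, with diffuse reflection, at the solution $F^\varepsilon$ of Theorem B(i). Let $\Sigma_\varepsilon$ be the set of $\lambda\in\mathbb C$ admitting a nonzero mode $e^{\lambda t}\sqrt\mu g$ of zero mass with $wg$ bounded. Let $\Sigma_0$ be the set of eigenvalues of the Dirichlet problem
$$\begin{gathered}\lambda y+u\cdot\nabla y+y\cdot\nabla u+\nabla\mathfrak p'=\mathfrak v\Delta y+\vartheta\nabla\varphi,\qquad\operatorname{div}y=0,\\ \lambda(\vartheta-\tfrac25\bar\vartheta)+u\cdot\nabla\vartheta+y\cdot\nabla(\theta+\tfrac25\varphi)=\kappa\Delta\vartheta .\end{gathered}$$
The mean $\bar\vartheta$ appears because the vessel is closed; compare [6].

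**Theorem C (stability spectrum).** *Every point of $\Sigma_0$ is a limit of points of $\Sigma_\varepsilon$. Conversely, if $\varepsilon_i\to0$, $\lambda_i\in\Sigma_{\varepsilon_i}$ and $\operatorname{Re}\lambda_i$ is bounded below, then a subsequence converges to a point of $\Sigma_0$. In particular, $\sup\operatorname{Re}\Sigma_\varepsilon\to\sup\operatorname{Re}\Sigma_0$.*

Thus a linearly unstable nondegenerate flow gives a linearly unstable positive Boltzmann state, and a strictly stable flow acquires no growing acoustic or kinetic mode. This applies, for example, to Rayleigh–Bénard convection in any smooth container.

Theorem C concerns eigenvalues; we do not treat the nonlinear evolution. We also make no claim about families of solutions that violate (3) for every fixed $N$.

### 1.4 Method

The proof has three main parts.

1. **Existence.** The linear kinetic solution operator converges *in norm* to a compact Stokes operator (§3). Leray's topological degree can therefore be transferred to (1) (§4).
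2. **Positivity.** We prove it directly, since large steady states need not be stable.
3. **A priori bounds.** We apply a Korn-type estimate to $\log F$ and combine it with the entropy identity and a Leray–Hopf extension of the boundary data (§5). This needs no closeness to equilibrium.

The linear estimates build on the $L^2$–$L^6$–$L^\infty$ method of [17, 11]. Combining Stokes test functions with the conservation laws is an idea found in [21, 12]. The use of $\log F$ in a quantitative H-theorem goes back to [9], and the use of Korn inequalities with entropy production to [10]. The exclusion of acoustic modes in §7 is related to the boundary damping studied in [18].

## 2. Preliminaries

We write $\langle\cdot,\cdot\rangle$ for integration over $\Omega\times\mathbb R^3$, and $|\cdot|_\gamma$ for the $L^2$ norm with measure $|n\cdot v|\,dS\,dv$. Set
$$\|h\|_*=\|\nu^{-1/2}h\|_{L^2},\qquad |f|_Y=\int|f|\langle v\rangle w_0^{-1}dv,\qquad |\!|\!|f|\!|\!|=\|f\|_4+\varepsilon^{3/4}\|wf\|_\infty .$$
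We define $\rho_g,u_g,\theta_g$ by $Pg=(\rho_g+u_g\cdot v+\theta_g\frac{|v|^2-3}2)\sqrt\mu$.

### 2.1 Collisions

We use the following standard facts [8, 17]:
$$\begin{gathered}\int fLf\,dv\gtrsim\int\nu|f^\perp|^2dv,\qquad\|Lf\|_*\lesssim\|f^\perp\|_2,\qquad P\Gamma=0,\\ \|\Gamma(f,g)\|_*\lesssim\min\big(\|f\|_4\|g\|_4,\ \|wf\|_\infty\|g\|_2\big),\qquad\|w\Gamma(f,g)/\nu\|_\infty\lesssim\|wf\|_\infty\|wg\|_\infty .\end{gathered}\tag{4}$$

Let $\Gamma_+(f,g)=\iint b\sqrt{\mu_*}f'g'_*\,d\omega\,dv_*$. Then $L=\nu-K$ and $K=K_2-K_1$, with $K_2f=\Gamma_+(f,\sqrt\mu)+\Gamma_+(\sqrt\mu,f)$. The kernels $k_i\ge0$ are $O(|v-v'|^{-1})$ and satisfy [17, Lemma 3]
$$\int k_i(v,v')\frac{w(v)}{w(v')}\,dv'\lesssim\langle v\rangle^{-1}.\tag{5}$$

For every $\eta>0$ and every $g$ with $|g|\le1/w$,
$$\frac w\nu\big(|Kf|+|\Gamma_+(f,g)|\big)\le\eta\|wf\|_\infty+C_\eta|f|_Y.\tag{6}$$
To see this for large $|v|$, use (5) for $K$. For $\Gamma_+$, note that $w/(w'w_*')\le\langle v\rangle/(\langle v'\rangle\langle v'_*\rangle)\le1$. This ratio tends to zero as $|v|\to\infty$ in a fixed direction, for almost every $(v_*,\omega)$, so dominated convergence and rotation invariance apply. For bounded $v$, both operators have kernels $O(|v-v'|^{-1})$, by Carleman's representation. The regions where $|v-v'|$ is small or $|v'|$ is large give the first term of (6), and the remaining region gives the second.

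If $h$ is a polynomial times $\sqrt\mu$ and $Ph=0$, then $g=L^{-1}h$ satisfies
$$|g|+|\nabla_vg|\lesssim1/w.\tag{7}$$
The bound on $g$ is classical [7]. For the gradient, differentiate $g=\nu^{-1}(h+Kg)$. The explicit kernels satisfy $|\nabla_vk_i|\,w(v)/w(v')\lesssim\langle v\rangle|v-v'|^{-2}e^{-c|v-v'|^2}$, which gives (7).

### 2.2 Transport

Let $\mathcal Tg=\mu^{-1/2}D(\sqrt\mu g)$, and let $\mathcal W$ be the Banach space of $g$ with $wg$ and $w\mathcal Tg/\nu$ bounded. Such functions are absolutely continuous along almost every characteristic. They have traces that inherit their pointwise bounds, and they obey the chain rule and Green's formula [5, 8]:
$$\langle\mathcal Tg,\Psi\rangle=\int_\gamma g\Psi\,(n\cdot v)-\big\langle g,\ v\cdot\nabla\Psi+\varepsilon E\cdot(\nabla_v+\tfrac v2)\Psi\big\rangle.\tag{8}$$

On $\gamma$ put
$$z[g]=\sqrt{2\pi}\int_{n\cdot v>0}g\sqrt\mu\,(n\cdot v)\,dv,\qquad g^\flat=g-z[g]\sqrt\mu .$$
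Call $r$ *flux-free* if $\int_{n\cdot v<0}r\sqrt\mu\,(n\cdot v)\,dv=0$ at almost every boundary point. Write $M_w=\sqrt{2\pi}(\mu+\varepsilon\sqrt\mu\,m_\varepsilon)$. Then $m_\varepsilon$ is flux-free, and
$$m_\varepsilon=m_0+O(\varepsilon e^{-|v|^2/5}),\qquad m_0=\Big(u_w\cdot v+\theta_w\frac{|v|^2-4}2\Big)\sqrt\mu .$$
Problem (1) becomes
$$\mathcal Tf+\varepsilon^{-1}Lf=\Gamma(f,f)+E\cdot v\sqrt\mu,\qquad f^\flat|_{\gamma_-}=m_\varepsilon(1+\varepsilon z[f]),\qquad\langle f,\sqrt\mu\rangle=0.\tag{9}$$
Every solution with $wf$ bounded belongs to $\mathcal W$.

### 2.3 The fluid operators

Let $A=(v\otimes v-\frac13|v|^2I)\sqrt\mu$ and $B=\frac12v(|v|^2-5)\sqrt\mu$. Put $\hat A=L^{-1}A$ and $\hat B=L^{-1}B$. Isotropy defines $\mathfrak v$ and $\kappa$ through
$$\int\hat A_{ij}A_{kl}\,dv=\mathfrak v\big(\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}-\tfrac23\delta_{ij}\delta_{kl}\big),\qquad\int\hat B_iB_j\,dv=\tfrac52\kappa\,\delta_{ij}.$$

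Let $\mathcal H=\{W=(\xi,\psi)\in H_0^1(\Omega)^4:\operatorname{div}\xi=0\}$. Whenever $\operatorname{div}\xi=0$,
$$v\cdot\nabla f_W=L\hat W,\qquad\text{where }\ \hat W=\hat A:\nabla\xi+\hat B\cdot\nabla\psi .$$
For $V=(u,\theta)$ define
$$\begin{gathered}\mathfrak a(V,W)=\int\mathfrak v\nabla u:\nabla\xi+\tfrac52\kappa\nabla\theta\cdot\nabla\psi,\qquad\mathfrak c(V,W)=\int\nabla\varphi\cdot(u\psi-\theta\xi),\\ \mathfrak b(V,W)=\int u\otimes u:\nabla\xi+\tfrac52\theta u\cdot\nabla\psi .\end{gathered}$$
The weak form of (2) is $(\mathfrak a+\mathfrak c)(V,W)=\mathfrak b(V,W)+\int\Phi\cdot\xi$ for all $W\in\mathcal H$.

If $g=Pg$, then $\Gamma(g,g)=\frac12L(g^2/\sqrt\mu)$ by [4]. Hence
$$\langle\Gamma(g,g),\hat W\rangle=\mathfrak b\big((u_g,\theta_g),W\big).\tag{10}$$

The form $\mathfrak c$ is skew. By Lax–Milgram we may define $\mathcal Sq\in\mathcal H$, and $S_0(h,k)=f_Z$ with $Z\in\mathcal H$, by
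$$\mathfrak a(\mathcal Sq,W)=\langle q,\hat W\rangle,\qquad(\mathfrak a+\mathfrak c)(Z,W)=\langle h,\hat W\rangle+\langle k,f_W\rangle\qquad(W\in\mathcal H).$$
Both are bounded from the norm $\|\cdot\|_*$ into $H^1$. In particular, $S_0$ is compact into $\mathfrak X=L^4(\Omega;L^2(\nu\,dv))$.

### 2.4 Extension of the boundary data

Let $d=\operatorname{dist}(\cdot,\partial\Omega)$. Let $\chi_0$ be a cutoff equal to $1$ near $0$ and supported in $[0,1)$. Extend $u_w,\theta_w$ smoothly to $\Omega$. For small $\delta>0$ put
$$V_\delta=(U,\Theta)=\Big(\operatorname{curl}\big(d\,\chi_0(d/\delta)\,u_w\times\nabla d\big),\ \chi_0(d/\delta)\,\theta_w\Big).$$
Then $\operatorname{div}U=0$. Since $u_w$ is tangent, $V_\delta=(u_w,\theta_w)$ on $\partial\Omega$. Also $|\nabla V_\delta|\lesssim\delta^{-1}\mathbf 1_{d<\delta}\le\delta/d^2$. Hardy's inequality therefore gives
$$\int|\nabla V_\delta|\,|Z|^2\le C\delta\,\|\nabla Z\|_{L^2}^2\qquad(Z\in H_0^1),\tag{11}$$
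with $C$ independent of $\delta$.

## 3. The linear problem

**Lemma 1.** *Let $g\in\mathcal W$ satisfy $\mathcal Tg+\varepsilon^{-1}\tilde\nu g=\varepsilon^{-1}J+H$ with $\tilde\nu\gtrsim\nu$. Assume that $|g|\le|z[g]|\sqrt\mu+|r|$ on $\gamma_-$, and that $|wJ|/\nu\le\eta\|wg\|_\infty+C_\eta|g|_Y$ for every $\eta>0$. Then, for $3<p<\infty$ and small $\varepsilon$,*
$$\|wg\|_\infty\lesssim\varepsilon^{-3/p}\big\||g|_Y\big\|_{L^p(\Omega)}+\mathcal J,\qquad\mathcal J=\varepsilon\|wH/\nu\|_\infty+\|wr\|_\infty .$$

*Proof.* Put $M=\|wg\|_\infty$ and $z=z[g]$. Let $\varrho=|g|_Y$, extended by zero outside $\Omega$. Extend $E$ to $\mathbb R^3$ with bounded $C^1$ norm. Let $(X_t,\mathsf V_t)$ be the backward characteristic from $(x,v)$, with exit time $t_b\le\infty$.

Commuting $D$ with the weights changes $\tilde\nu$ by $O(\varepsilon^2\nu)$. Duhamel's formula thus gives, almost everywhere in $\Omega\times\mathbb R^3$ and on $\gamma_+$,
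$$|wg|\lesssim e^{-ct_b/\varepsilon}\|z\|_\infty+\mathcal J+\eta M+C_\eta I,\qquad I=\int_0^{t_b}\frac{\nu(\mathsf V_t)}\varepsilon e^{-\frac c\varepsilon\int_0^t\nu(\mathsf V_s)ds}\varrho(X_t)\,dt.\tag{12}$$
Since $I\lesssim\|\varrho\|_\infty$, a fixed small $\eta$ yields
$$M\lesssim\|z\|_\infty+\|\varrho\|_\infty+\mathcal J.\tag{13}$$

For $0<t\le1$ we have $\nabla_vX_t=-t(\mathrm{Id}+O(\varepsilon))$. So $v\mapsto X_t$ is injective, and $\|\varrho(X_t)\|_{L^p_v}\lesssim t^{-3/p}\|\varrho\|_{L^p}$. Because $p>3$, the factor $t^{-3/p}$ is integrable, and
$$\int I\,w_0^{-1}dv\lesssim\varepsilon^{-3/p}\|\varrho\|_{L^p}+e^{-c/\varepsilon}M.$$

On each set $\{n\cdot v\ge1/s,\ |v|\le s\}\subset\gamma_+$, the time $t_b$ is bounded below uniformly in $x$ and $\varepsilon$. When (12) is inserted in the definition of $z$, the first term therefore contributes $o(1)\|z\|_\infty$, which can be absorbed. Inserting (12) next in the definition of $\varrho$ gives
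$$\|z\|_\infty+\|\varrho\|_\infty\lesssim\mathcal J+\eta M+C_\eta\big(\varepsilon^{-3/p}\|\varrho\|_{L^p}+e^{-c/\varepsilon}M\big).$$
Combine this with (13), taking $\eta$ and then $\varepsilon$ small. ∎

Define
$$\beta_g=\int|g^\flat|\,w^{-1}|n\cdot v|\,dv,\qquad\mathcal E_p(g)=\|g^\perp\|_p+\|\beta_g\|_{L^{2p/3}(\partial\Omega)}+\varepsilon\|g\|_2 .$$

**Lemma 2.** *Let $g\in\mathcal W$ have zero mass, and put $q=\mathcal Tg$. For $2\le p\le6$,*
$$\|g-f_{\mathcal Sq}\|_p\lesssim\mathcal E_p(g)+\|Pq\|_2 .$$

*Proof.* Take a smooth $\Upsilon=(\Upsilon_1,\Upsilon_2)$ with $\|\Upsilon\|_{L^{p'}}\le1$. Solve
$$-\mathfrak v\Delta\xi+\nabla\pi=\Upsilon_1,\qquad-\tfrac52\kappa\Delta\psi=\Upsilon_2,\qquad W=(\xi,\psi)\in\mathcal H,\qquad\textstyle\int\pi=0 .$$
By Stokes regularity [15], $\nabla W$ and $\pi$ are bounded in $W^{1,p'}$. The Sobolev and trace theorems then bound them in $L^2(\Omega)$ and in $L^{(2p/3)'}(\partial\Omega)$.

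Use (8) with $\Psi=\hat W-\pi\sqrt\mu$. The definitions in §2.3 give
$$-\langle Pg,v\cdot\nabla\Psi\rangle=\int(u_g,\theta_g)\cdot\Upsilon,\qquad\langle q,\hat W\rangle=\int\mathcal Sq\cdot\Upsilon .$$
Since $\int v\sqrt\mu\,\Psi\,dv=0$, only $g^\flat$ contributes to the boundary integral. By (7), all remaining terms are $O(\mathcal E_p(g)+\|Pq\|_2)$. By duality, this bounds $(u_g,\theta_g)-\mathcal Sq$ in $L^p$.

Next let $\Upsilon_0\in L^{p'}$ have mean zero. Bogovskii's theorem [15] gives $\Xi\in W_0^{1,p'}$ with $\operatorname{div}\Xi=\Upsilon_0$ and $\|\Xi\|_{W^{1,p'}}\lesssim\|\Upsilon_0\|_{L^{p'}}$. Taking $\Psi=\Xi\cdot v\sqrt\mu$ in (8) yields
$$\Big|\int(\rho_g+\theta_g)\Upsilon_0\Big|\lesssim\big(\mathcal E_p(g)+\|Pq\|_2\big)\|\Upsilon_0\|_{L^{p'}}.$$
Since $\int\rho_g=0$, this bounds $\rho_g+\theta_g-\bar\theta_g$ in $L^p$. Finally, $Pg=f_{(u_g,\theta_g)}+(\rho_g+\theta_g-\bar\theta_g)\sqrt\mu$. ∎

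Now consider
$$\mathcal Tg+\varepsilon^{-1}Lg=h+\varepsilon k,\qquad g^\flat|_{\gamma_-}=\varepsilon m_\varepsilon z[g]+r,\qquad\langle g,\sqrt\mu\rangle=0.\tag{14}$$
We assume that $Ph=0$, $\langle k,\sqrt\mu\rangle=0$, $r$ is flux-free, and $wh/\nu$, $wk/\nu$, $wr$ are bounded. Set
$$\mathcal N_2=\|h\|_*+\|k\|_*+\varepsilon^{-1/2}|r|_\gamma,\qquad\mathcal N=\mathcal N_2+\varepsilon^{3/2}\|w(h+\varepsilon k)/\nu\|_\infty+\varepsilon^{1/2}\|wr\|_\infty .$$

**Proposition 3.** *For small $\varepsilon$, problem (14) has a unique solution $g=S_\varepsilon(h,k,r)\in\mathcal W$. It satisfies*
$$\|g\|_2+\varepsilon^{-1}\|g^\perp\|_2+\varepsilon^{-1/2}|g^\flat|_\gamma\lesssim\mathcal N_2,\qquad\|g\|_6+\varepsilon^{1/2}\|wg\|_\infty\lesssim\mathcal N,\tag{15}$$
$$\|g-S_0(h,k)\|_p\lesssim\mathcal E_p(g)+\varepsilon\|k\|_*\qquad(p=2,4),\tag{16}$$
$$\|g-S_0(h,k)\|_4+\varepsilon^{3/4}\|wg\|_\infty\lesssim\varepsilon^{1/4}\mathcal N.\tag{17}$$

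*Proof.* **Energy estimate.** For later use, allow complex $g$ and an extra term $\varepsilon\lambda g$ on the left of the equation. Multiply by $\varepsilon^{-1}e^{\varepsilon\varphi}$ times the conjugate of $g$, integrate, and take real parts.

The weight $e^{\varepsilon\varphi}$ cancels the contribution of $\nabla\varphi$. At each boundary point, $g^\flat$ is orthogonal to $\sqrt\mu$ on both $\gamma_+$ and $\gamma_-$, so the two terms in $|z|^2$ cancel. We obtain
$$\begin{aligned}&\operatorname{Re}\lambda\,\|e^{\varepsilon\varphi/2}g\|_{L^2}^2+c\varepsilon^{-2}\|g^\perp\|_2^2+c\varepsilon^{-1}|g^\flat|_\gamma^2\\&\qquad\le C\Big(\|h\|_*^2+\|k\|_*\|g\|_2+\varepsilon^{-1}|r|_\gamma^2+\varepsilon\|g\|_2^2+\varepsilon\|z\|^2_{L^2(\partial\Omega)}\Big).\end{aligned}\tag{18}$$
Extend $n$ smoothly to $\Omega$ and repeat the computation with the weight $(n\cdot v)\langle v\rangle^{-2}$. This gives
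$$\|z\|^2_{L^2(\partial\Omega)}\lesssim|g^\flat|_\gamma^2+\|g\|_2^2+\varepsilon|\operatorname{Re}\lambda|\,\|g\|_{L^2}^2+\|h+\varepsilon k-\varepsilon^{-1}Lg\|_*^2.\tag{19}$$

For $0\le\lambda\le1$, Lemma 2 with $p=2$ gives $\|g\|_2\lesssim\varepsilon^{-1}\|g^\perp\|_2+|g^\flat|_\gamma+\mathcal N_2$. With (18) and (19), this proves the first part of (15).

**Higher integrability.** Let $M=\|wg\|_\infty$. For $p\ge3$, interpolation gives
$$\mathcal E_p(g)\lesssim(\varepsilon\mathcal N)^{2/p}M^{1-2/p}+(\varepsilon^{1/2}\mathcal N)^{3/p}M^{1-3/p}+\varepsilon\mathcal N.\tag{20}$$
By (6) and Lemmas 1 and 2 with $p=6$,
$$\varepsilon^{1/2}M\lesssim\|g\|_6+\mathcal N\lesssim\mathcal N+\mathcal N^{1/3}(\varepsilon^{1/2}M)^{2/3}+\mathcal N^{1/2}(\varepsilon^{1/2}M)^{1/2}.$$
Young's inequality completes the proof of (15), uniformly for $0\le\lambda\le1$.

**The limit.** Take $\lambda=0$ and test (14) with $f_W$, for $W\in\mathcal H$. On the boundary $f_W$ is a constant multiple of $\sqrt\mu$, and $g$ has zero mass flux. Hence
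$$-\langle\varepsilon^{-1}Lg,\hat W\rangle=\langle k,f_W\rangle+\int E\cdot(\rho_g\xi+u_g\psi).\tag{21}$$
It follows that $Z=\mathcal S(\mathcal Tg)$ satisfies
$$\mathfrak a(Z,W)=\langle h+\varepsilon k,\hat W\rangle+\langle k,f_W\rangle+\int E\cdot(\rho_g\xi+u_g\psi).$$
If $g$ is replaced by $f_Z$ and $E$ by $-\nabla\varphi$, the last integral becomes $-\mathfrak c(Z,W)$. Therefore
$$\|f_Z-S_0(h,k)\|_p\lesssim\|g-f_Z\|_2+\varepsilon\|g\|_2+\varepsilon\|k\|_* .$$
Since $P\mathcal Tg=\varepsilon Pk$, Lemma 2 gives (16). Then (15) and (20) with $p=4$ give (17).

**Existence.** Fix a small $\varepsilon$. For $0\le s\le1$, consider the operator on $\mathcal W$
$$g\mapsto(H,r)=\big(\varepsilon g+\mathcal Tg+\varepsilon^{-1}(\nu-sK)g,\ (g-sz[g]\sqrt\mu)|_{\gamma_-}\big).$$
Give the target the norm $\mathcal J$ of Lemma 1. At $s=0$ the operator is invertible by Duhamel's formula.

In the energy identity the zeroth-order terms control $c\varepsilon\|g\|_2^2$, while the force contributes only $O(\varepsilon^2)\|g\|_2^2$. Thus $\|g\|_2^2\le C_\varepsilon(M\mathcal J+\mathcal J^2)$. Lemma 1 with $p=4$ gives $M\le C_\varepsilon(\|g\|_2^{1/2}M^{1/2}+\mathcal J)$. Hence $M\le C_\varepsilon\mathcal J$ uniformly in $s$, and the method of continuity gives invertibility at $s=1$.

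Now restrict to $g$ with zero mass and zero boundary flux, and to $H$ with zero mass and flux-free $r$. Between these spaces consider
$$g\mapsto\big(t\varepsilon g+\mathcal Tg+\varepsilon^{-1}Lg,\ (g^\flat-(1-t)\varepsilon m_\varepsilon z[g])|_{\gamma_-}\big),\qquad0\le t\le1 .$$
At $t=1$ this is invertible, by the previous paragraph and conservation of mass. The proof of (15) is uniform in $t$. So the operator is invertible at $t=0$. ∎

## 4. Existence and positivity

Fix a small $\delta$ and put $f_*=f^0_{V_\delta}$. Then $f_*$ has zero mass and $f_*^\flat=m_0$. With $f=f_*+g$, problem (9) is equivalent to $g=T_\varepsilon g$, where
$$\begin{gathered}T_\varepsilon g=S_\varepsilon\big(\Gamma(f,f)-v\cdot\nabla f_{V_\delta},\ k_\varepsilon,\ r_\varepsilon\big),\\ k_\varepsilon=\Phi\cdot v\sqrt\mu-E\cdot(\nabla_v-\tfrac v2)f_*,\qquad r_\varepsilon=m_\varepsilon-m_0+\varepsilon m_\varepsilon z[f_*]=O(\varepsilon/w).\end{gathered}$$
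Its limit is the smooth compact map on $\mathfrak X$
$$T_0g=S_0\big(\Gamma(f,f)-v\cdot\nabla f_{V_\delta},\ k_0\big).$$

By (4), a source $\Gamma(g_1,g_2)$ has $\mathcal N\lesssim|\!|\!|g_1|\!|\!|\,|\!|\!|g_2|\!|\!|$. So (17) shows that, on sets bounded in $|\!|\!|\cdot|\!|\!|$,
$$\|T_\varepsilon g-T_0g\|_4+\varepsilon^{3/4}\|wT_\varepsilon g\|_\infty\lesssim\varepsilon^{1/4}.\tag{22}$$
For the same reason, the corresponding Lipschitz constants with respect to $|\!|\!|\cdot|\!|\!|$ are $O(\varepsilon^{1/4})$.

**Lemma 4.** *The fixed points of $T_0$ are the functions $f^0_V-f_*$ with $V\in\mathfrak F$. They form a compact set, and $I-T_0$ has degree $1$ on large balls.*

*Proof.* Let $0\le s\le1$. By (10), $g=sT_0g$ means that $g=f_Z$ with $Z\in\mathcal H$ and
$$(\mathfrak a+\mathfrak c)(Z,W)=s\Big[\mathfrak b(V_\delta+Z,W)-(\mathfrak a+\mathfrak c)(V_\delta,W)+\int\Phi\cdot\xi\Big].$$
At $s=1$ this is (2) for $V=V_\delta+Z$.

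Take $W=Z$. Integration by parts gives $\mathfrak b(V_\delta+Z,Z)=-\mathfrak b(Z,V_\delta)+O_\delta(\|\nabla Z\|_{L^2})$. For small $\delta$, (11) absorbs the quadratic term. Hence $Z$ is bounded in $\mathcal H$ uniformly in $s$, and homotopy invariance gives the degree. ∎

The index of $V$ in Theorem A is that of the corresponding fixed point of $T_0$.

**Proposition 5.** *Let $\mathcal O\subset\mathfrak X$ be bounded and open, with $\deg(I-T_0,\mathcal O,0)$ defined and nonzero. For small $\varepsilon$, the map $T_\varepsilon$ has a fixed point $g\in\mathcal O$ with $|\!|\!|g|\!|\!|\lesssim1$.*

*Proof.* Let $\mathcal O$ lie in the ball of radius $R_0$. By compactness of $T_0$, there is $c_0>0$ with $\|g-T_0g\|_4\ge c_0$ on $\partial\mathcal O$. Fix $\eta>0$ sufficiently small.

Averages over fine product partitions, truncated in $v$, converge strongly to the identity on $\mathfrak X$. Since $S_0$ is compact, there is therefore a finite-rank operator $\Pi$, with range in $\{wg\in L^\infty\}$, such that $(I-\Pi)T_0$ is bounded by $\eta$ and $\eta$-Lipschitz on the ball of radius $R_0+2$.

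Put $\mathcal R=T_\varepsilon-\Pi T_0$. By (22), for small $\varepsilon$ the map $\mathcal R$ is bounded by $2\eta$ and $2\eta$-Lipschitz in $|\!|\!|\cdot|\!|\!|$ on $\{|\!|\!|g|\!|\!|\le R_0+2\}$.

If $y\in\operatorname{Ran}\Pi$ and $\|y\|_4\le R_0$, then $|\!|\!|y|\!|\!|\le R_0+1$ for small $\varepsilon$. The contraction principle gives a continuous map $y\mapsto g(y)$ with
$$g(y)=y+\mathcal R(g(y)),\qquad|\!|\!|g(y)-y|\!|\!|\le2\eta .$$

The finite-dimensional map $y\mapsto\Pi T_0(g(y))$ is within $C\eta$ of both $\Pi T_0y$ and $T_0y$, with $C$ independent of $\eta$. Hence the Brouwer degree of $y-\Pi T_0(g(y))$ on $\mathcal O\cap\operatorname{Ran}\Pi$ equals $\deg(I-T_0,\mathcal O,0)$. This map therefore has a zero $y$, and then $g(y)=T_\varepsilon g(y)$.

Finally, $\|y-T_0y\|_4\le C\eta$ and $T_0$ is Lipschitz on bounded sets. For small $\eta$, this forces $\operatorname{dist}(y,\partial\mathcal O)>2\eta$, so $g(y)\in\mathcal O$. ∎

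**Lemma 6.** *If $f$ solves (9) with $|\!|\!|f|\!|\!|\lesssim1$ and $\varepsilon$ is small, then $F\in\mathfrak B_\varepsilon$.*

*Proof.* Since $|\varepsilon f|\lesssim\varepsilon^{1/4}/w$, only $F\ge0$ needs proof. Let $G=F/\sqrt\mu=G^+-G^-$ and $\nu_F=\iint bF_*\,d\omega\,dv_*$. Then $\nu_F\ge\nu/2$ and $G^+\le\sqrt\mu+C\varepsilon^{1/4}/w$.

Moreover, $G<0$ is possible only for $|v|\ge R_\varepsilon$, where $R_\varepsilon\to\infty$. The chain rule and (5) give
$$\begin{aligned}\varepsilon\mathcal TG^-+\nu_FG^-&\le\mathbf 1_{G<0}\big[\Gamma_+(G^+,G^-)+\Gamma_+(G^-,G^+)\big]\\&\lesssim(R_\varepsilon^{-1}+\varepsilon^{1/4})\frac\nu w\|wG^-\|_\infty .\end{aligned}$$
The outgoing flux $j$ is positive, so $G^-=0$ on $\gamma_-$. Integration along characteristics gives $\|wG^-\|_\infty\le o(1)\|wG^-\|_\infty$. Hence $G^-=0$. ∎

## 5. A priori bounds far from equilibrium

We now show that the bounds (3) alone force $|\!|\!|f|\!|\!|\lesssim1$.

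Let $\mathbb B$ be the unit ball in velocity space. Let $\Pi_{\mathbb B}$ be the $L^2(\mathbb B)$ projection onto $\operatorname{span}\{1,v,|v|^2\}$. With $\Delta_F=F'F_*'-FF_*$, the entropy production is
$$\mathcal D=\frac14\iiint b\,\Delta_F\log\frac{F'F_*'}{FF_*}\,d\omega\,dv_*\,dv .$$

**Lemma 7.** *Let $F(v)$ satisfy (3), and let $0<\rho\lesssim1$. Then*
$$\int|Q(F,F)|\,w_0\,dv+\|Q(F,F)\|_{L^2(\mathbb B)}+\|(I-\Pi_{\mathbb B})\log F\|_{L^2(\mathbb B)}\lesssim\mathcal D^{1/2},\tag{23}$$
$$\big|(F-\rho\mu)/\sqrt\mu\big|_Y\lesssim\|F-\rho\mu\|_{L^1(\mathbb B)}+\mathcal D^{1/2}.\tag{24}$$

*Proof.* The inequality $(s-t)\log(s/t)\ge(s-t)^2/\max(s,t)$ and (3) give
$$\iiint b\,\Delta_F^2\,e^{3(|v|^2+|v_*|^2)/8}\lesssim\mathcal D .$$
By Cauchy–Schwarz, $\iiint b|\Delta_F|w_0\lesssim\mathcal D^{1/2}$, and both bounds on $Q$ follow.

We will use a geometric observation twice. For hard spheres, $b\,d\omega$ is a constant multiple of $|v-v_*|\,d\sigma$, where $v',v_*'=\frac12(v+v_*\pm|v-v_*|\sigma)$.

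> $(*)$ If $R\ge1$, $|v|\le1.1R$ and $|v_*|\le0.1$, then $|v'|,|v'_*|\le R$ for at least half of the directions $\sigma$.

Indeed, both squared speeds are at most $0.61R^2(1+|\cos\angle(\sigma,v+v_*)|)$.

**The logarithm.** By the lower bound in (3), $\mathcal D$ controls the quadratic form
$$\iiint b\,\mathbf 1_{v,v_*,v',v'_*\in\mathbb B}\,(\ell+\ell_*-\ell'-\ell_*')^2$$
at $\ell=\log F$. The associated operator on $L^2(\mathbb B)$ is a multiplication operator, bounded below by $(*)$, plus an integral operator with kernel $O(|v-v'|^{-1})$. The latter is Hilbert–Schmidt. So the form is coercive on the orthogonal complement of its null space.

To identify the null space, mollify one of its elements. On a slightly smaller ball, the result satisfies $\ell(v)+\ell(v+e+e')=\ell(v+e)+\ell(v+e')$ whenever $e\perp e'$. Its Hessian is therefore $c(v)I$, and symmetry of third derivatives makes $c$ constant. Thus the null space is $\operatorname{span}\{1,v,|v|^2\}$, which proves (23).

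**Proof of (24).** For $H=F-\rho\mu$ we have
$$HF_*=H'F_*'+\rho\mu'H'_*-\rho\mu H_*-\Delta_F.\tag{25}$$
Take absolute values and integrate against $b$ over the collisions in $(*)$. Using $F_*\ge1/N$ and the collision change of variables, we get
$$\int_{|v|\le1.1R}|H|\le C_R\Big(\int_{|v|\le R}|H|+\mathcal D^{1/2}\Big).$$
Iteration controls $H$ on every fixed ball by the right side of (24).

Now integrate the absolute value of (25) against $bw_0$ over all collisions. The left side controls $\int|H|\langle v\rangle w_0$. Since $w_0'w_{0*}'=w_0w_{0*}$, the two gain terms are bounded by
$$C\int|H|\,w_0\iint b\Big(\frac1{w_0'}+\frac1{w_{0*}'}\Big)e^{-|v_*|^2/4}\,d\omega\,dv_*\,dv .$$
The inner integral is $o(\langle v\rangle)$ as $|v|\to\infty$, by dominated convergence. The loss term is $O(\int|H|\langle v\rangle)$. Outside a large fixed ball, these terms are absorbed by the left side. This proves (24). ∎

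**Proposition 8.** *For small $\varepsilon$, every $F\in\mathfrak B_\varepsilon$ is strictly positive and satisfies $|\!|\!|f|\!|\!|\lesssim1$.*

*Proof.* By (3), $j\asymp1$ and $DF\ge-C\varepsilon^{-1}\langle v\rangle F$. A backward characteristic with $|v|\ge1$ reaches the wall in bounded time, and its velocity changes by $O(\varepsilon)$. Thus $F\ge c_\varepsilon e^{-|v|^2}$. This proves positivity and justifies the entropy computations below.

Put $F_w=jM_w$. Define the Darrozès–Guiraud boundary information and the total dissipation by
$$\mathcal I=\int_{\gamma_+}\Big(F\log\frac F{F_w}-F+F_w\Big)(n\cdot v),\qquad\Lambda^2=\varepsilon^{-4}\int_\Omega\mathcal D+\varepsilon^{-3}\mathcal I .$$

**Step 1: a Korn estimate for $\log F$.** On $\Omega\times\mathbb B$ set
$$\ell=\varepsilon^{-1}\log(F/\mu),\qquad\Pi_{\mathbb B}\ell=\alpha+y\cdot v+\vartheta|v|^2,\qquad q=D\ell=\varepsilon^{-2}Q(F,F)/F+E\cdot v .$$
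By (3) and (23),
$$|\ell|\lesssim\varepsilon^{-1},\qquad\|\ell-\Pi_{\mathbb B}\ell\|_{L^2}\lesssim\varepsilon\Lambda,\qquad\|q\|_{L^2}\lesssim1+\Lambda .$$
On $\partial\Omega\times\mathbb B$, the function $\ell$ is the sum of a function of $x$, a bounded function, and $\ell_b=\varepsilon^{-1}\log(F/F_w)$. We have $|\ell_b|\lesssim\varepsilon^{-1}$, and the definition of $\mathcal I$ gives $|\ell_b\mathbf 1_{\mathbb B}|_\gamma\lesssim\varepsilon^{1/2}\Lambda$.

Choose radial $\zeta_1,\zeta_2\in C_c^\infty(\mathbb B)$ with $\int v_1^2v_2^2\zeta_1=1$, $\int v_1^2\zeta_2=0$ and $\int v_1^2|v|^2\zeta_2=1$. For $(\xi,\psi)\in H_0^1(\Omega)^4$, put
$$\Psi=\zeta_1\,v\otimes v:\nabla\xi+\zeta_2\,v\cdot\nabla\psi .$$
Then $\int v\Psi\,dv=0$, and for smooth $(\xi,\psi)$,
$$\int\Pi_{\mathbb B}\ell\ v\cdot\nabla\Psi\,dv=(y,\vartheta)\cdot\mathcal A(\xi,\psi),\qquad\mathcal A(\xi,\psi)=(\Delta\xi+2\nabla\operatorname{div}\xi,\ \Delta\psi).$$

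Let $Z\in H_0^1(\Omega)^4$ be the weak solution for $-\mathcal A$ with right side $(\xi,\psi)\mapsto\langle q,\Psi\rangle$. Then $\|\nabla Z\|_{L^2}\lesssim1+\Lambda$.

As in Lemma 2, solve the Dirichlet problem $-\mathcal A(\xi,\psi)=\Upsilon$. This strongly elliptic system has $W^{2,p'}$ estimates. Green's formula reads
$$\int\big((y,\vartheta)-Z\big)\cdot\Upsilon=\langle\ell-\Pi_{\mathbb B}\ell,\,v\cdot\nabla\Psi\rangle+\langle\varepsilon\ell,\,E\cdot\nabla_v\Psi\rangle-\int_\gamma\ell\,\Psi\,(n\cdot v).$$
The part of $\ell$ depending only on $x$ drops out of the boundary integral. Duality and interpolation give
$$\|(y,\vartheta)-Z\|_{L^2}\lesssim1+\varepsilon^{1/2}\Lambda,\qquad\|(y,\vartheta)-Z\|_{L^4}\lesssim1+\Lambda^{1/2}+\varepsilon^{1/8}\Lambda^{3/4}.\tag{26}$$
In particular $\|(y,\vartheta)\|_{L^4}\lesssim1+\Lambda$.

Next test with $\zeta(v)\,v\cdot\Xi$, where $0\ne\zeta\in C_c^\infty(\mathbb B)$ is nonnegative and radial and $\Xi$ is a Bogovskii field. This bounds $\alpha+c\vartheta$ minus its mean, for a constant $c$. Hence $\|\alpha-\bar\alpha\|_{L^4}\lesssim1+\Lambda$.

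Set $\rho=e^{\varepsilon\alpha}\asymp1$ and $G=(F-\rho\mu)/\sqrt\mu$. On $\mathbb B$ we have $|F-\rho\mu|\lesssim\varepsilon|\ell-\alpha|$. Lemma 7 and the trivial bound $|G|_Y\lesssim1$ give
$$|G|_Y\lesssim\varepsilon\,|(y,\vartheta)|+\min(1,\mathcal D^{1/2}).\tag{27}$$
The last term has $L^4$ norm at most $(\int\mathcal D)^{1/4}\le\varepsilon\Lambda^{1/2}$. Therefore $|(F-e^{\varepsilon\bar\alpha}\mu)/\sqrt\mu|_Y$ has $L^4$ norm $O(\varepsilon(1+\Lambda))$. The mass constraint then gives $e^{\varepsilon\bar\alpha}=1+O(\varepsilon(1+\Lambda))$. We conclude that
$$\big\||f|_Y\big\|_{L^4}\lesssim1+\Lambda.\tag{28}$$

**Step 2: the entropy identity.** Take $V_\delta=(U,\Theta)$ as in §2.4, with a new $\delta$ to be chosen. Let
$$\chi=-\frac52\log(1+\varepsilon\Theta)-\frac{|v-\varepsilon U|^2}{2(1+\varepsilon\Theta)}.$$
This is a collision invariant. On the wall it differs from $\log F_w$ by a function of $x$. Multiply (1) by $\log F-\chi$ and integrate. Since the mass flux vanishes and $F,F_w$ have the same outgoing flux, the boundary term equals $\mathcal I$. Thus
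$$\varepsilon^3\Lambda^2=-\iint F\,D\chi .$$

We evaluate the right side using three facts.

- $\iint\mu\,v\cdot\nabla\chi=\int\operatorname{div}\frac{\varepsilon U}{1+\varepsilon\Theta}=0$.
- $\sqrt\mu\,v\cdot\nabla\chi=\varepsilon L\hat V_\delta+O_\delta(\varepsilon^2\langle v\rangle^3\sqrt\mu)$.
- By (28), $\iint F\,\varepsilon E\cdot\nabla_v\chi=\varepsilon^2\int\nabla\varphi\cdot(u_f-U)+O_\delta(\varepsilon^3(1+\Lambda))$. The integral vanishes, because $u_f$ and $U$ are solenoidal and tangent to the wall.

Together with (28), they give
$$\Lambda^2\le\varepsilon^{-1}|\langle Lf,\hat V_\delta\rangle|+C_\delta(1+\Lambda).$$

Now $\varepsilon Lf=LG=\rho^{-1}\big(\Gamma(G,G)-Q(F,F)/\sqrt\mu\big)$. By (7), $|\hat V_\delta|/\sqrt\mu\lesssim|\nabla V_\delta|\,w_0$. Using $w_0'\le w_0w_{0*}$ in the weak form of $\Gamma$, and then (23) and (27), we find
$$\Big|\int\varepsilon Lf\,\hat V_\delta\,dv\Big|\lesssim|\nabla V_\delta|\big(|G|_Y^2+\mathcal D^{1/2}\big)\lesssim|\nabla V_\delta|\big(\varepsilon^2|(y,\vartheta)|^2+\mathcal D^{1/2}\big).$$
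Apply the Hardy estimate (11) to $Z$, and (26) to $(y,\vartheta)-Z$. The result is
$$\Lambda^2\le C\delta(1+\Lambda)^2+C_\delta(1+\Lambda+\varepsilon\Lambda^2),$$
where $C$ does not depend on $\delta$. Choosing $\delta$ and then $\varepsilon$ small gives $\Lambda\lesssim1$.

**Step 3: the strong norms.** Rewrite the equation in (9) as
$$\mathcal Tf+\varepsilon^{-1}\nu_Ff=\varepsilon^{-1}\big(Kf+\Gamma_+(f,\varepsilon f)\big)+E\cdot v\sqrt\mu .$$
By (3), $\nu_F\gtrsim\nu$ and $|\varepsilon f|\lesssim1/w$. So (6), (28) and Lemma 1 with $p=4$ give $\|wf\|_\infty\lesssim\varepsilon^{-3/4}$.

Applying (15) to $f-f_*$ gives $\|f^\perp\|_2\lesssim\varepsilon(1+\|f\|_4^2)$. Hence
$$\|f^\perp\|_4\lesssim\|f^\perp\|_2^{1/2}\|wf\|_\infty^{1/2}\lesssim\varepsilon^{1/8}(1+\|f\|_4).$$
Since $\|Pf\|_4\lesssim1$ by (28), it follows that $\|f\|_4\lesssim1$. ∎

**Proof of Theorem A.** Lemma 4, Proposition 5 and Lemma 6 show that $\mathfrak B_\varepsilon$ is nonempty. Proposition 8 and (15) give positivity and the uniform bounds.

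For $F\in\mathfrak B_\varepsilon$ and $g=f-f_*$, estimate (22) gives $\|g-T_0g\|_4\lesssim\varepsilon^{1/4}$. Since $T_0$ is compact, every such sequence with $\varepsilon\to0$ has a subsequence converging in $\mathfrak X$ to a fixed point of $T_0$. This proves the convergence statement.

For the converse, apply Proposition 5 and Lemma 6 to arbitrarily small balls around the isolated fixed point. ∎

## 6. Proof of Theorem B

Write $f^0=f^0_V$. The derivative of $T_0$ at $f^0-f_*$ is
$$\mathcal Kg=S_0(2\Gamma(f^0,g),0).$$
It is compact for both $\|\cdot\|_2$ and $\|\cdot\|_4$. By (10) and nondegeneracy, $I-\mathcal K$ is invertible for both norms.

**Existence and uniqueness.** The index of $V$ is $\pm1$, so Theorem A gives solutions with $f^\varepsilon\to f^0$ in $\mathfrak X$.

Suppose that $f_1,f_2$ come from $\mathfrak B_\varepsilon$ and lie within $r_0$ of $f^0$. Their difference satisfies $g=S_\varepsilon(\Gamma(f_1+f_2,g),0,0)$. By (17) and Proposition 8,
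$$|\!|\!|g|\!|\!|\lesssim\|g-\mathcal Kg\|_4+\varepsilon^{3/4}\|wg\|_\infty\lesssim(r_0+\varepsilon^{1/4})\,|\!|\!|g|\!|\!| .$$
So $g=0$ when $r_0$ and $\varepsilon$ are small.

**The rate.** Define
$$f^1=L^{-1}\big(\Gamma(f^0,f^0)-v\cdot\nabla f_V\big)+\varpi\sqrt\mu,\qquad\varpi=\mathfrak p+\tfrac13|u|^2+\tfrac12\varphi^2-\bar\theta\varphi,$$
with $\mathfrak p$ normalized so that $\int\varpi=0$. The first term of $f^1$ equals $\frac12((f^0)^2/\sqrt\mu)^\perp-\hat V$. By (7), $f^1$ and its first derivatives are $O(1/w)$. Its moments are
$$u_{f^1}=0,\qquad\int Af^1dv=u\otimes u-\tfrac13|u|^2I-\mathfrak v(\nabla u+\nabla u^T),\qquad\int Bf^1dv=\tfrac52(\theta u-\kappa\nabla\theta).$$

Put
$$\tilde k=\Phi\cdot v\sqrt\mu-E\cdot(\nabla_v-\tfrac v2)f^0-\mathcal Tf^1=O(\nu/w).$$
Its mass moment is zero. Up to $O(\varepsilon)$, its moments against $v\sqrt\mu$ and $\frac12(|v|^2-5)\sqrt\mu$ are
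$$\Phi+\theta\nabla\varphi+\mathfrak v\Delta u-u\cdot\nabla u-\nabla\mathfrak p\qquad\text{and}\qquad\tfrac52(\kappa\Delta\theta-u\cdot\nabla\theta)-u\cdot\nabla\varphi .$$
Both vanish by (2). Thus $P\tilde k=O(\varepsilon/w)$.

Let $R=f^\varepsilon-f^0-\varepsilon f^1$. Then $R=S_\varepsilon(h,P\tilde k,r)$, where
$$\begin{aligned}h&=2\Gamma(f^0,R)+\Gamma(f^\varepsilon-f^0,R)+\varepsilon\Gamma(f^\varepsilon+f^0,f^1)+\varepsilon\tilde k^\perp,\\ r&=m_\varepsilon-m_0+\varepsilon m_\varepsilon z[f^0+\varepsilon f^1]-\varepsilon(f^1)^\flat=O(\varepsilon/w).\end{aligned}$$
The function $r$ is flux-free because $u_{f^1}=0$. These data satisfy $\mathcal N\lesssim|\!|\!|R|\!|\!|+\varepsilon^{1/2}$. By (17) and the invertibility of $I-\mathcal K$,
$$|\!|\!|R|\!|\!|\lesssim\big(\varepsilon^{1/4}+\|f^\varepsilon-f^0\|_4\big)|\!|\!|R|\!|\!|+\varepsilon^{3/4}.$$
Hence $|\!|\!|R|\!|\!|\lesssim\varepsilon^{3/4}$ and $\mathcal N\lesssim\varepsilon^{1/2}$. Now (15) gives
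$$\|wR\|_\infty\lesssim1,\qquad\|R^\perp\|_2\lesssim\varepsilon^{3/2},\qquad|R^\flat|_\gamma\lesssim\varepsilon .$$
In particular $\mathcal E_2(R)\lesssim\varepsilon$. By (16) with $p=2$,
$$\|R\|_2\lesssim\|R-\mathcal KR\|_2\lesssim\varepsilon+\|f^\varepsilon-f^0\|_4\|R\|_4\lesssim\varepsilon .$$
This proves (i).

**Generic forces.** We follow the argument of Foias and Temam [14]. The weak form of (2) defines a smooth map $\mathcal H\times C^1(\overline\Omega)\to\mathcal H'$ in the variables $(V-V_\delta,\Phi)$. Its derivative in the first variable is Fredholm of index zero, so the full derivative has closed range.

Suppose $(\xi,\psi)\in\mathcal H$ annihilates that range. Varying $\Phi$ gives $\xi=0$. Varying $V$ in the direction $(0,\psi)$ then gives $\int|\nabla\psi|^2=0$, because $\int\psi\,u\cdot\nabla\psi=0$. So the full derivative is onto.

By the Sard–Smale theorem [22], for a dense set of $\Phi$ all solutions are nondegenerate. The set of such $\Phi$ is open, because $T_0$ is compact and the bound in Lemma 4 is locally uniform in $\Phi$.

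For such $\Phi$, the compact set $\mathfrak F$ is finite. Its indices are $\pm1$ and sum to $1$, so its cardinality is odd. By Theorem A, for small $\varepsilon$ every element of $\mathfrak B_\varepsilon$ lies in one of the neighbourhoods given by (i). This proves the bijection. ∎

## 7. Proof of Theorem C

The kinetic and fluid eigenvalue problems are $g=\mathcal M_\varepsilon(\lambda)g$ and $g=\mathcal M_0(\lambda)g$, where
$$\mathcal M_\varepsilon(\lambda)g=S_\varepsilon(2\Gamma(f^\varepsilon,g),-\lambda g,0),\qquad\mathcal M_0(\lambda)g=S_0(2\Gamma(f^0,g),-\lambda g).$$
Both act on complex functions of zero mass. The identification of the fluid problem uses (10) and the formula
$$\langle f_{(y,\vartheta)},f_{(\xi,\psi)}\rangle=\int y\cdot\xi+\tfrac52\big(\vartheta-\tfrac25\bar\vartheta\big)\psi .$$

### 7.1 Every fluid eigenvalue is attained

The family $\mathcal M_0(\lambda)$ is compact and holomorphic, and $I-\mathcal M_0(0)$ is invertible. So $\Sigma_0$ is discrete. Take a small closed disc centred at $\lambda_0\in\Sigma_0$ and containing no other eigenvalue. By (17), uniformly on the disc,
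$$\|(\mathcal M_\varepsilon-\mathcal M_0)g\|_4+\varepsilon^{3/4}\|w\mathcal M_\varepsilon g\|_\infty\le o(1)\,|\!|\!|g|\!|\!|.\tag{29}$$

As in Proposition 5, $\mathcal M_\varepsilon$ is a finite-rank operator plus an operator of norm less than $1$ for $|\!|\!|\cdot|\!|\!|$. Thus $I-\mathcal M_\varepsilon$ is Fredholm of index zero. On the boundary circle, (29) gives $|\!|\!|g|\!|\!|\lesssim|\!|\!|(I-\mathcal M_\varepsilon)g|\!|\!|$.

Suppose the disc contains no point of $\Sigma_\varepsilon$ along a sequence $\varepsilon\to0$. Then the inverse is holomorphic on the disc, and the maximum principle extends this bound to $\lambda_0$. But a fluid eigenfunction $g_0$ has $wg_0$ bounded, by elliptic regularity, and (29) gives $|\!|\!|(I-\mathcal M_\varepsilon(\lambda_0))g_0|\!|\!|\to0$. This is a contradiction.

### 7.2 There are no other eigenvalues in the limit

Take eigenfunctions with $\|g\|_2=1$ along a sequence $\varepsilon\to0$, with $\operatorname{Re}\lambda$ bounded below. By Theorem B, $h=2\Gamma(f^\varepsilon,g)$ has $\|h\|_*\lesssim1$. Estimates (18) and (19) give
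$$\varepsilon^{-1}\|g^\perp\|_2+\varepsilon^{-1/2}|g^\flat|_\gamma+\|z\|_{L^2(\partial\Omega)}+|\operatorname{Re}\lambda|\lesssim1 .$$
The bound on $\operatorname{Re}\lambda$ uses $\|Pg\|_2\to1$.

Put $\tau=\varepsilon\operatorname{Im}\lambda$ and $q=h-\varepsilon^{-1}Lg-\varepsilon(\operatorname{Re}\lambda)g$. Then $\|q\|_*\lesssim1$ and $Pq\to0$. Extending $g$ and $q$ by zero, we have on $\mathbb R^3\times\mathbb R^3$
$$(i\tau+v\cdot\nabla)g=q-\varepsilon E\cdot(\nabla_v-\tfrac v2)g-(n\cdot v)\,g\,\delta_{\partial\Omega}.\tag{30}$$

**Compactness.** Let $J$ collect the moments of the right side of (30) against $e$ and $v_le$, for $e$ in a basis of $\ker L$. By the trace theorem, $J$ is bounded in $H^{-3/4}(\mathbb R^3)$.

By homogeneity and finite dimensionality, for $e\in\ker L$ and $\zeta\in\mathbb R^3$,
$$\|(\tau+v\cdot\zeta)e\|_{L^2_v}\gtrsim(|\tau|+|\zeta|)\,\|e\|_{L^2_v}.$$
Apply the Fourier transform $\mathcal F$ in $x$ to (30), and pair with $(\tau+v\cdot\zeta)\mathcal FPg$. This gives
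$$\|\mathcal FPg\|_{L_v^2}\lesssim\|\mathcal Fg^\perp\|_{L_v^2}+\frac{|\mathcal FJ|}{|\tau|+|\zeta|}.$$
For $s\ge1$, the $L^2$ norm of $\mathcal FPg$ on $\{|\tau|+|\zeta|\ge s\}$ is therefore $O(\varepsilon+s^{-1/4})$.

Since $\|Pg\|_2\to1$, the numbers $\tau$ are bounded. Since the supports are bounded, the sequence $g$ is precompact. Along a subsequence, $\tau\to\tau_0$ and $g\to g_0=Pg_0\ne0$ in $\|\cdot\|_2$. Denote the density, velocity and temperature of $g_0$ by $(\rho,y,\vartheta)$.

**Boundary values.** Pass to the limit in (30) and take moments against $A$ and $B$. The limiting boundary term is a multiple of $(n\cdot v)\sqrt\mu$, which is orthogonal to both. Hence $\nabla\vartheta$ and the trace-free symmetric gradient of $y$ belong to $L^2(\mathbb R^3)$. By Plancherel, $(y,\vartheta)\in H^1(\mathbb R^3)$. These functions vanish outside $\Omega$, so $(y,\vartheta)\in H_0^1(\Omega)^4$.

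**No acoustic modes.** In $\Omega$, the limiting conservation laws are
$$i\tau_0\rho+\operatorname{div}y=0,\qquad i\tau_0y+\nabla(\rho+\vartheta)=0,\qquad\tfrac32i\tau_0\vartheta+\operatorname{div}y=0 .$$
Suppose $\tau_0\ne0$. Then $\rho=\frac32\vartheta$ and $\nabla\vartheta=-\frac25i\tau_0y\in H_0^1$. So the zero extension of $\vartheta$ is a compactly supported $H^2(\mathbb R^3)$ solution of $\Delta\vartheta+\frac35\tau_0^2\vartheta=0$. It must vanish, which gives $g_0=0$, a contradiction.

Thus $\tau_0=0$. The conservation laws and the zero-mass condition now give $g_0=f_Z$ with $0\ne Z\in\mathcal H$.

**Conclusion.** Use (21) with $k=-\lambda g$ and with $W$ the complex conjugate of $Z$. It shows that $\lambda\langle g,f_W\rangle$ is bounded, while $\langle g,f_W\rangle\to\|g_0\|_{L^2}^2>0$. So a subsequence of $\lambda$ converges to some $\lambda_0$. Passing to the limit in (16) with $p=2$ gives $g_0=\mathcal M_0(\lambda_0)g_0$. Hence $\lambda_0\in\Sigma_0$. ∎
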